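\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\G}{\mathcal G}
\newcommand{\1}{\mathbf 1}
\newcommand{\slfvs}{S$\Lambda$FVS}

\title{Branching Brownian motion and the speed of selective sweeps\\ in the spatial $\Lambda$-Fleming-Viot process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For how long does branching Brownian motion describe the ancestry of a gene under selection in a spatial population, and how quickly does the gene spread? Etheridge, Freeman, Penington and Straulino proved that in dimensions $d\ge2$, for fixed neighbourhood size and over bounded time intervals, the rescaled ancestral selection graph converges to a branching Brownian motion with some positive rate. We prove convergence uniformly over all neighbourhood sizes $\N$, up to rescaled time $(\frac12-\delta)\log\log(1/s)$, where $s$ is the selection coefficient. In the plane, for fixed $\N$, the constant $\frac12$ is optimal. We also identify the rate: for planar events of a single radius it is $s\N/(\N+\log(1/s))$ per generation.

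Beyond this horizon coalescence changes the picture. We show that a sweep advances at Fisher's speed for the reduced rate, multiplied by $1-\pi^2/(2\log^2K)+O(\log\log K/\log^3K)$, where $K$ is an explicit effective population size. This is the Brunet-Derrida correction, for a locally interacting population in every dimension $d\geq 2$.
\end{abstract}

\section{Introduction}

This article has a biological and a mathematical purpose. The first is to measure how much random genetic drift slows the wave of advance of \cite{fisher} in two or more dimensions. The second is to find the range of validity of the branching Brownian approximation to the ancestry of such a population.

We work with the spatial $\Lambda$-Fleming-Viot process with selection (\slfvs), constructed by \cite{EVY} from the neutral model of \cite{BEV}. It has a selection coefficient $s$ and an impact $u$, which is inversely proportional to the neighbourhood size $\N$. Its dual is a system of branching and coalescing random walks. When $u$ and $s$ vanish at suitable polynomial rates and $d\ge2$, coalescence disappears from the scaling limit and one recovers the Fisher-KPP equation; see \cite{EVY}, and \cite{FP} for the fluctuations.

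The work closest to ours is \cite{EFPS}, in which $u$ is fixed. Theorem~2.7 of that paper states that, over a bounded interval of rescaled time, the dual converges to a branching Brownian motion with some rate in $(0,\infty)$. In the plane only a fraction of order $1/\log(1/s)$ of the branches survive. The non-coalescence constant that governs the rate also appears in the super-Brownian limit of \cite{CP}.

Theorem~\ref{thm:bbm} strengthens that result. It holds uniformly over $u\in(0,1]$, and so joins the two regimes above through a crossover at $\N\asymp\log(1/s)$. It holds on a growing time interval, whose length is optimal in the planar setting of \cite{EFPS}. Proposition~\ref{prop:kappa} evaluates the planar branching rate, exactly so for events of a single radius.

Theorem~\ref{thm:speed} concerns infinite time, and gives the speed of a sweep to second order. First order speeds in higher dimensions are known for the biased voter model \citep{DFL,FGLS} and for branching random walk with competition \citep{MP}. The second order term is the one predicted by \cite{BD}. In one dimension it was established by \cite{BG} for branching random walk with a fixed population size, and by \cite{MMQ} for the stochastic Fisher-KPP equation. Our error term has the same order as that of \cite{MMQ}. Multidimensional systems with global regulation are studied in \cite{BZ}, but we know of no earlier proof of the correction for a population that is regulated locally in dimension $d\ge2$.

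Section~\ref{sec:model} contains the definitions, the results and an outline of the argument. Section~\ref{sec:bio} interprets the results. The two theorems are proved in Sections~\ref{sec:bbm} and~\ref{sec:speed}.

\section{The model and main results}\label{sec:model}

\subsection{The model}

Fix $d\ge2$ and a finite measure $\mu$ on $(0,R]$ whose support contains $R$. Write $B_r(x)$ for a closed ball, $B_r=B_r(0)$, and $|B_r|$ for its volume. We choose the unit of time, a \emph{generation}, so that an ancestral lineage jumps at rate one. Thus we assume that $\int|B_r|\,\mu(dr)=1$, and reproduction events $(t,x,r)$ form a Poisson point process of intensity
\[
u^{-1}\,dt\otimes dx\otimes\mu(dr).
\]
Here $u\in(0,1]$ is the impact. The selection coefficient is $s\in(0,1)$.

\begin{defn}[\slfvs]
Let $w_t(y)$ be the frequency of the unfavoured type at $y$. At an event $(t,x,r)$, let $\bar w$ be the mean of $w_{t-}$ over $B_r(x)$. With probability $(1-s)\bar w+s\bar w^2$ set $w_t=(1-u)w_{t-}+u$ on this ball, and otherwise set $w_t=(1-u)w_{t-}$ on it. Nothing changes outside the ball.
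\end{defn}

\begin{defn}[The dual]
The dual $\Xi_t$ is a finite collection of lineages in $\R^d$. Each event is selective with probability $s$ and otherwise neutral. It has a first parent and, if selective, a second parent, placed independently and uniformly in its ball. It marks each lineage in the ball independently with probability $u$. If any are marked, they are removed and one lineage is placed at each parent.
\end{defn}

\begin{prop}[\citealp{EVY}]\label{prop:dual}
For $k\ge1$ and $\varphi\in C_c((\R^d)^k)$,
\[
\E_{w_0}\int\varphi(x_1,\dots,x_k)\prod_{j=1}^kw_t(x_j)\,dx
=\int\varphi(x_1,\dots,x_k)\,\E_{\{x_1,\dots,x_k\}}\Big[\prod_{y\in\Xi_t}w_0(y)\Big]dx.
\]
\end{prop}

By approximation this holds for all integrable $\varphi$. Unless stated otherwise, $\Xi$ starts from one lineage at the origin, and words such as `descendant' refer to the direction of time of the dual. The descendants of any set of lineages themselves evolve as a dual. A \emph{path} follows a lineage, choosing one parent at each event that marks it. A \emph{first-parent lineage} always chooses the first.

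A first-parent lineage is a copy of the rate one random walk $X$ with jump density $m$ and variance $\sigma^2$ per coordinate. Two lineages at separation $x$ coalesce at rate $\eta(x)\le u$. Here
\[
m(x)=\int\frac{|B_r\cap B_r(x)|}{|B_r|}\,\mu(dr),\qquad
\sigma^2=\frac1d\int|x|^2m(x)\,dx,\qquad
\eta(x)=u\int|B_r\cap B_r(x)|\,\mu(dr).
\]
As in \cite{EFPS}, the neighbourhood size is $\N=2d|B_1|\sigma^2/\int\eta$. It is a constant multiple of $1/u$.

Let $\zeta_t$ be the separation of two first-parent lineages, so that $\zeta_t=0$ once they have coalesced. Under $\P_x$ we have $\zeta_0=x$. Under $\P$, $\zeta_0$ has density $m$, which is the law of the separation of the two parents of a selective event that marks a given lineage.

\subsection{The main results}

Throughout, $\ell=\log(1/s)$ and $s$ is small. The constants $c,C>0$, and those implicit in $O(\cdot)$ and $\asymp$, may depend on $d$, $\mu$ and the fixed parameters $\delta$, $A$ below. They never depend on $s$ or $u$.

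\begin{prop}\label{prop:kappa}
If $d=2$, the limit $\kappa=\lim_{t\to\infty}(\log t)\P[\zeta_t\ne0]$ exists, $\kappa\ge c$, and $\kappa=\N+O(1)$. If in addition $\mu$ is a point mass, then $\kappa=\N=2/u$.

If $d\ge3$, then $\kappa=\lim_{t\to\infty}\P[\zeta_t\ne0]$ satisfies $\kappa\ge\max(c,1-Cu)$.
\end{prop}

Define the effective branching rate $V$ and the effective population size $K$ by
\begin{equation}\label{eq:VK}
V=\frac{s\kappa}{\N+\ell},\quad K=\N+\ell\quad(d=2);\qquad\qquad
V=s\kappa,\quad K=\N s^{1-d/2}\quad(d\ge3).
\end{equation}
Then $cs/\ell\le V\le Cs$ and $K\ge\ell$. In \emph{natural units}, time is measured in multiples of $1/V$ and distance in multiples of $\sigma/\sqrt V$. Let $\mathcal P$ be the set of paths of the dual in natural units. Let $\mathrm{BBM}$ be the set of paths of a binary branching Brownian motion from the origin, with branching rate one and unit variance per coordinate. Write $d_T$ for the Hausdorff distance between sets of paths, for the uniform norm on $[0,T]$.

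\begin{theorem}\label{thm:bbm}
Fix $\delta\in(0,\frac12)$.
\begin{enumerate}
\item[(i)] Let $d\ge2$ and $T=(\frac12-\delta)\log\ell$. There are couplings under which, uniformly in $u\in(0,1]$,
\[
\P\big[d_T(\mathcal P,\mathrm{BBM})\le\ell^{-1/4}\big]\to1\qquad\text{as }s\to0.
\]
\item[(ii)] Let $d=2$ and $T=(\frac12+\delta)\log\ell$. Suppose that $u$ is fixed or, more generally, that $u\ell\to\infty$. There is $\epsilon>0$ such that $\P[d_T(\mathcal P,\mathrm{BBM})\le\epsilon]\to0$ as $s\to0$, whatever the couplings.
\end{enumerate}
\end{theorem}

\begin{remark}
Fix $u$, and take $s=(\log n)/n$ if $d=2$ and $s=1/n$ if $d\ge3$. Then $nV\to\kappa$, so (i) contains Theorem~2.7 of \cite{EFPS}. In that paper $\mu$ is not normalised and the intensity has no factor $u^{-1}$, so the limiting rate is $u\kappa\int|B_r|\,\mu(dr)$. For $d=2$ and $\mu=\delta_r$ it equals $2\pi r^2$, whatever the impact.
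\end{remark}

Fix a unit vector $e$ and let $M_t=\max\{x\cdot e:x\in\Xi_t\}$. Suppose that the favoured type initially fills the half-space $\{x\cdot e\le0\}$ and is absent elsewhere. By Proposition~\ref{prop:dual} and symmetry, its expected frequency at time $t$ is $\P[M_t\ge x\cdot e]$ for almost every $x$. The speed of $M_t$ is therefore the speed of the sweep.

\begin{theorem}\label{thm:speed}
Let $d\ge2$. For every $s$ and $u$, $M_t/t$ converges in $L^1$ to a constant $v_*$. For each fixed $A>0$, uniformly in $u\in[s^A,1]$, as $s\to0$,
\begin{equation}\label{eq:speed}
v_*=\sigma\sqrt{2V}\left(1-\frac{\pi^2}{2(\log K)^2}+O\Big(\frac{\log\log K}{(\log K)^3}\Big)\right).
\end{equation}
\end{theorem}

For instance, in the plane, with events of radius $r$ and fixed impact,
\[
v_*=r\sqrt{\frac{2s}{2+u\log(1/s)}}\left(1-\frac{\pi^2+o(1)}{2(\log\log(1/s))^2}\right).
\]

\begin{remark}
Outside the setting of Theorem~\ref{thm:bbm}(ii) we do not claim that the horizon in (i) is optimal. For $u\ge s^A$ we expect the true threshold to be $\frac12\log K$, but we have not proved this in general.
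\end{remark}

\subsection{Sketch of proof}

The separation $\zeta$ is reversible with respect to Lebesgue measure. In the plane this lets us construct a harmonic function for it that equals $\N+2\log^+|x|+O(1)$, uniformly in $u$. The survival probability of a new branch follows, with a small error.

We then cut time into intervals slightly shorter than $1/s$, and compare the dual with a branching random walk in which the descendants of different lineages evolve independently during each interval. Removing short-lived branches on such a timescale is an idea of \cite{DZ} and \cite{EFPS}. Up to logarithmic factors, two established branches interact with probability $1/K$. The comparison is thus exact until there are about $K^{1/2}$ branches, which explains the constant $\frac12$.

For the speed, an exponential submartingale of the forwards process shows that the expected size of the dual is at most $K$ times a polynomial in time. As in \cite{BG}, a bound on the population limits how far paths can rise above a line. We turn this into a renewal inequality which uses only first moments. For the lower bound we keep just the lineages in a moving strip, so narrow that interactions remove few of them. Both bounds use the sine weights familiar from branching Brownian motion with absorption; see \cite{BBS}.

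\section{Biological background}\label{sec:bio}

Nothing in this section is needed for the proofs.

\cite{maruyama} found that, under conservative migration, spatial structure leaves the fixation probability of a favoured allele unchanged. The submartingale in Lemma~\ref{lem:size} is a form of his invariance principle. The speed of spread enjoys no such invariance, and it is an input to theories of hitchhiking in spatial populations such as that of \cite{BEKV}.

Our results separate two effects of drift on that speed. The first is competition between close relatives. In the plane, with events of one radius, it multiplies the selection coefficient by $\N/(\N+\log(1/s))$. The denominator has the same form as in the Wright-Mal\'ecot formula for identity by descent \citep{BDE}, with selection in the place of mutation. Whether a neighbourhood is large or small is therefore decided by comparing $\N$ with $\log(1/s)$.

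The second effect is saturation behind the tip of the wave, which is governed by $K$. For fixed $\N$ its relative size is of order $(\log(1/s))^{-2}$ when $d\ge3$. In the plane it is much larger, of order $(\log\log(1/s))^{-2}$.

\section{Proof of Theorem~\ref{thm:bbm}}\label{sec:bbm}

We use two standard estimates for the walk $X$ started at $0$. For $t\ge1$, Doob's inequality for exponential martingales gives
\begin{equation}\label{eq:tail}
\P\Big[\sup_{t'\le t}|X_{t'}|\ge y\sqrt t\Big]\le Ce^{-y}.
\end{equation}
Since $m$ is bounded, the local limit theorem gives, for $t\ge1$,
\begin{equation}\label{eq:llt}
\sup_x\P[|x+X_t|\le4R]\le Ct^{-d/2},\qquad
\inf_{|x|\le a\sqrt t}\P[|x+X_t|\le2R]\ge c_at^{-d/2}.
\end{equation}
A path of the dual is marked at rate one, and its continuations then have mean displacement measure $(1+s)m(x)\,dx$. Hence for non-negative functionals $F$ of a path on $[0,t]$,
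\begin{equation}\label{eq:mto}
\E\sum_{\text{paths}}F(\text{path})=e^{st}\,\E F\big((X_{(1+s)t'})_{t'\le t}\big).
\end{equation}
Our auxiliary scales, which we have not tried to optimise, are
\[
\tau=s^{-1}\ell^{-100},\qquad r_0=\sqrt\tau\,\ell^{-20},\qquad \alpha=\frac{\log\ell}{K}+\ell^{-30}.
\]

\subsection{Pairs of paths}

Here we use the original units, and all functions are set to zero at the absorbing state $0$. For $x\neq 0$, the generator of $\zeta$ is
\begin{align*}
\G F(x)&=2\int q(x,y)\big(F(y)-F(x)\big)\,dy-\eta(x)F(x),\\
q(x,y)&=\int\frac{|B_r(x)\cap B_r(y)|-u\,|B_r(x)\cap B_r(y)\cap B_r|}{|B_r|}\,\mu(dr).
\end{align*}
The subtracted term accounts for events that mark both lineages. The kernel $q$ is symmetric, $\int q(x,y)\,dy=1-\eta(x)$, and $(1-u)m(x-y)\le q(x,y)\le m(x-y)$. Moreover $q(x,y)=m(x-y)$ unless $x,y\in B_{2R}$, and $\eta=0$ outside $B_{2R}$. Let $U$ be uniform on $[0,\tau]$ and independent of $\zeta$.

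\begin{lemma}\label{lem:local}
We have $\P_x[\zeta_1=0]\ge cu$ for $0<|x|\le4R$, and $\P[|\zeta_1|>5R]\ge c$.
\end{lemma}

\begin{lemma}\label{lem:close}
For $0<|x|\le2R$, $\P_x[0<|\zeta_U|\le r_0]\le C\ell^{-39}$.
\end{lemma}

\begin{lemma}\label{lem:harm}
Let $d=2$ and $H_0(x)=2\log^+(|x|/2R)$. There is a function $F\ge0$ such that $(H_0+F)(\zeta_t)$ is a martingale, $\int\eta F=\N\int\eta$, and $F(x)=\N+O(1)$ for $x\ne0$.
\end{lemma}

\begin{lemma}\label{lem:surv}
We have $\P[\zeta_U\ne0]=(V/s)(1+O(\alpha))$. If $d=2$ and $0<|x|\le2R$, then $\P_x[\zeta_\tau\ne0]\le C\N/\ell$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Events marking the first lineage arrive at rate one, and their law relative to that lineage does not depend on $u$. Given these, events marking only the second lineage arrive at rate at most one. So with conditional probability at least $e^{-1}$ there are none of the latter in $[0,1]$.

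If $|x|\le4R$, then with probability at least $c$ the former events bring the first lineage within $R$ of the starting point of the second and then cover that point, all by time $1$. The covering event marks the second lineage with probability $u$. This proves the first claim.

If $|\zeta_0|\ge R$, which has positive probability under $m$, then with probability at least $c$ these events instead carry the first lineage beyond distance $5R$ without ever covering the second.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:close}]
Let $\phi(y)=r_0^2\log(1+|y|^2/r_0^2)$. We claim that
\begin{equation}\label{eq:lyap}
\G\phi(y)+\eta(y)\ge c\,\1_{\{|y|\le r_0\}}\qquad(y\ne0).
\end{equation}
Since $d\ge2$, we have $\Delta\phi\ge0$ everywhere and $\Delta\phi\ge c$ on $B_{2r_0}$. Jumps from $|y|>2R$ are isotropic, so \eqref{eq:lyap} holds there.

On $B_{4R}$ we have $\phi(y)=|y|^2+O(r_0^{-2})$. Each lineage has zero drift, and hence so does $\zeta$. Therefore, for $0<|y|\le2R$,
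\[
\G\phi(y)\ge2\int q(y,z)|z-y|^2\,dz-Cr_0^{-2}.
\]
If $\eta(y)\le\frac12$, then $q(y,\cdot)$ has mass at least $\frac12$ and is bounded by $\sup m$, so the integral is at least $c$. If $\eta(y)>\frac12$, the term $\eta(y)$ suffices. This proves \eqref{eq:lyap}.

Now $\E_x\int_0^\infty\eta(\zeta_t)\,dt\le1$ and $\E_x|\zeta_\tau|^2\le C\tau$. Dynkin's formula and Jensen's inequality give
\[
c\tau\,\P_x[0<|\zeta_U|\le r_0]\le\E_x\phi(\zeta_\tau)+1\le Cr_0^2\log\ell.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:harm}]
Since $H_0$ vanishes on $B_{2R}$, we have $f:=\G H_0=2(m*H_0-H_0)$. The function $H_0$ is subharmonic, and harmonic outside $B_{2R}$. Thus $0\le f\le C\1_{B_{4R}}$. Let $\chi$ be smooth, compactly supported and equal to one near $0$, and put $\chi_n=\chi(\cdot/n)$. The measure $\Delta H_0$ has mass $4\pi$, so Taylor's theorem gives
\[
\int f=\lim_n\int2H_0\,(m*\chi_n-\chi_n)=\lim_n\sigma^2\int H_0\,\Delta\chi_n=4\pi\sigma^2=\N\int\eta.
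\]

Set $F(x)=\E_x\int_0^\infty f(\zeta_t)\,dt$. By Lemma~\ref{lem:local},
\[
cu\int_0^\infty\P_x[0<|\zeta_t|\le4R]\,dt\le\int_0^\infty\P_x[\zeta_t\ne0,\ \zeta_{t+1}=0]\,dt\le1.
\]
Hence $F\le C/u$, and $(H_0+F)(\zeta_t)$ is a martingale. Outside $B_{4R}$ the process $\zeta$ is a recurrent random walk. It therefore coalesces almost surely, that is, $\E_x\int_0^\infty\eta(\zeta_t)\,dt=1$ for $x\neq 0$. As $\G$ is bounded and symmetric on $L^2(dx)$, it follows that $\int\eta F=\int f=\N\int\eta$.

It remains to show that $\sup F-\inf F\le C$, the extrema being over $x\ne0$. This is clear for $u\ge\frac12$, so let $u<\frac12$. By recurrence, both extrema may be taken over $B_{4R}\setminus\{0\}$. We have $2q(x,y)\ge m(x-y)$ and $m^{*6}\ge c$ on $B_{5R}$. So for $0<|x|\le4R$ the law of $\zeta_1$ dominates a fixed multiple $c_1>0$ of the uniform law on $B_R$. Also $\P_x[\zeta_1=0]\le u$ and $0\le F(x)-\E_xF(\zeta_1)\le C$. With $\bar F$ the mean of $F$ over $B_R$, we obtain
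\[
c_1\bar F+(1-c_1-u)\inf F\le F(x)\le C+c_1\bar F+(1-c_1)\sup F.
\]
Since $u\inf F\le C$, this gives $c_1(\sup F-\inf F)\le C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kappa} and Lemma~\ref{lem:surv}]
Let $d=2$. On $\{r_0<|\zeta_U|\le\ell^2\sqrt\tau\}$ we have $H_0(\zeta_U)=\ell+O(\log\ell)$. The rest of $\{\zeta_U\ne0\}$ is controlled by Lemma~\ref{lem:close} and \eqref{eq:tail}. Thus for $0<|x|\le2R$,
\begin{equation}\label{eq:surv}
F(x)=\E_x(H_0+F)(\zeta_U)=\P_x[\zeta_U\ne0]\big(\N+\ell+O(\log\ell)\big)+O(\ell^{-38}).
\end{equation}
This gives the last claim of the lemma. Put $\kappa=\int mF$. Then $\kappa=\N+O(1)$, and $\kappa\ge\E H_0(\zeta_1)\ge c$ by Lemma~\ref{lem:local}. Integrating \eqref{eq:surv} against $m$ gives the first claim of the lemma. For fixed $u$ it also gives $\int_0^\tau\P[\zeta_t\ne0]\,dt\sim\kappa\tau/\log\tau$ as $\tau\to\infty$. By the monotone density theorem, $\kappa$ is the limit in the proposition.

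If $\mu$ is concentrated at $r$, then $m=\eta/\int\eta$, so $\kappa=\N$ by Lemma~\ref{lem:harm}. In this case $\sigma^2=r^2/2$ and $\int\eta=u\pi r^2$, whence $\N=2/u$.

Let $d\ge3$. Since $|x|^{2-d}$ is harmonic, $\zeta$ enters $B_{4R}$ from $x$ with probability at most $(4R/|x|)^{d-2}$. Lemma~\ref{lem:local} then gives $\kappa\ge c$, and Lemma~\ref{lem:close} gives
\[
0\le\P[\zeta_U\ne0]-\kappa\le C\ell^{-39}+(4R/r_0)^{d-2}=O(\alpha).
\]
Finally, the walk $\zeta_0+X_{2t}$ makes all the non-coalescing jumps of $\zeta$, together with further jumps at total rate $2\eta$. So the two can be coupled to agree until the first of these further jumps. Hence $1-\kappa\le2\int_0^\infty\E\eta(\zeta_0+X_{2t})\,dt\le Cu$.
\end{proof}

\subsection{Convergence to branching Brownian motion}

\subsubsection{Families}

A \emph{family} is a copy of the dual, started from one lineage and run for time $\tau$. Its \emph{children} are the lineages present at the end. In natural units it lasts for time
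\[
h=V\tau\in[c\ell^{-101},C\ell^{-100}].
\]
A family is \emph{wild} if one of its paths moves further than $b=\ell^{-48}$ natural units from its starting point. It is \emph{regular} if it is not wild and has either one child, or two children more than $r_0$ original units apart. To \emph{prune} a family, keep all its children if it is regular, none if it is wild, and otherwise only the end of its first-parent lineage.

Let $\rho$ and $\rho^-\le\rho$ be the mean measures of the displacements of the children before and after pruning. Both are isotropic. Write $|\rho|$ for the mass of $\rho$.

\begin{lemma}\label{lem:family}
A family is wild with probability at most $Ce^{-c\ell^2}$, irregular with probability at most $Ch\ell^{-38}$, and regular with two children with probability $h(1+O(\alpha))$. In natural units, for complex $|z|\le10$,
\begin{equation}\label{eq:laplace}
\int e^{z\,x\cdot e}\rho(dx)=\exp\big\{h(1+z^2/2)+O(h\alpha)\big\},
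\end{equation}
and the same holds for $\rho^-$.
\end{lemma}

\begin{proof}
Since $b/\sqrt h\ge c\ell^2$, \eqref{eq:tail} and \eqref{eq:mto} bound both the probability of being wild and $\int_{|x|>b}e^{10|x|}\rho(dx)$ by $Ce^{-c\ell^2}$.

By comparison with a Yule process of rate $s$, at least $k$ selective events affect the family with probability at most $(s\tau)^k$. Families with two or more such events therefore contribute $O(\ell^{-200})$ to all probabilities and to $|\rho|$. The time of the first selective event has density $se^{-st}$. If there is no other, the separation of its parents then evolves as $\zeta$ under $\P$.

Consequently $|\rho|-1$ and the probability of two children both equal $s\tau\P[\zeta_U\ne0]+O(\ell^{-200})$, which is $h(1+O(\alpha))$ by Lemma~\ref{lem:surv}. By Lemma~\ref{lem:close}, the probability of two children within distance $r_0$ is $O(\ell^{-139})$. This proves the first sentence.

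By symmetry we may replace the exponential in \eqref{eq:laplace} by $\cosh(z\,x\cdot e)$. The first-parent lineage has variance $h$ per coordinate, so it contributes $1+hz^2/2+O(hb^2)$. The other children contribute $h(1+O(\alpha))(1+O(b^2))$, with or without pruning. Wild families are negligible, and $h+b^2=O(\alpha)$.
\end{proof}

\subsubsection{The free system}

\begin{defn}[Free system]
Level $0$ consists of one particle at the origin. At time $k\tau$ each particle $v$ of level $k$ founds an independent family at its position $x_v$. The children of these families form level $k+1$.

Whenever an event marks lineages of one family, each lineage of every other family that lies in its ball is \emph{struck}, independently with probability $u$. Being struck does not affect the motion. Two families are \emph{in conflict} if an event of one strikes a lineage of the other.
\end{defn}

A \emph{retention rule} decides whether to keep a particle by looking at the families of its ancestors. Discarded particles found no families. Pruning is one such rule, and we call the result the \emph{pruned system}.

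Given a rule, we regard families as \emph{living} until they die in the following way. When an event of a living family strikes lineages of other living families, that family and all those struck die at once. Their descendants are never living.

\begin{lemma}\label{lem:couple}
For any retention rule, the free system and the dual can be coupled so that every living lineage is a lineage of the dual. If all particles are retained, the two have the same paths until the first conflict.
\end{lemma}

\begin{proof}
We label some lineages of the dual and sort them into families, beginning with the initial lineage. At each time $k\tau$ we remove the labels of the lineages that the rule discards, and each remaining labelled lineage begins a new family.

Consider events with a given ball that mark exactly a given non-empty set $S$ of labelled lineages, and suppose that $S$ meets $j$ families. In the free system, events with that ball whose marked or struck living lineages form the set $S$ occur at $j$ times this rate, because any of the $j$ families may own the event.

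If $j=1$, we label the parents and assign them to the family concerned. If $j\ge2$, we remove the labels of all $j$ families. We also remove them spontaneously, without altering the dual, at $j-1$ times the rate of the event. The labelled and the living lineages are now jump processes with the same rates, so we may identify them. The rest of the free system is sampled from its conditional law. If nothing is discarded, every lineage is labelled until the first death.
\end{proof}

Let $\psi(x)$ be the probability of a conflict between two families founded simultaneously at separation $x$. We read $\psi$ and $\rho$ in whichever units are in use.

\begin{lemma}\label{lem:conflict}
There is $\beta\le(\log K)^C/K$ with the following properties.
\begin{enumerate}
\item[(a)] $\psi(x)\le\beta$ whenever $|x|\ge r_0$ in the original units.
\item[(b)] $\sup_x\int\psi(x-y)\rho^{*j}(dy)\le\beta|\rho|^j/j$ for $j\ge1$.
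\end{enumerate}
Moreover, if $1\le nh\le\min(\ell,\log K)$, then
\begin{equation}\label{eq:conflict}
\P[\text{the pruned system has a conflict in levels }0,\dots,n]\le(\log K)^CK^{-1}e^{2nh}.
\end{equation}
\end{lemma}

\begin{proof}
We use the original units. Let $G(x)=\int_0^{5\tau}\P[|x+X_t|\le4R]\,dt$. Strikes between two families occur at a rate at most $2u$ times the number of pairs of their lineages within distance $2R$. Applying \eqref{eq:mto} to each family gives $\psi\le CuG$.

A conflict also requires two paths to come within $2R$, so $\psi(x)\le2\P[x+X\text{ visits }B_{2R}\text{ by time }4\tau]$. If $d=2$, then by \eqref{eq:llt} the expected time in $B_{4R}$ during the $\tau$ units after such a visit is at least $c\ell$. Hence also $\psi\le CG/\ell$. In all cases $\psi\le Cu_*G$, where $u_*=1/K$ if $d=2$ and $u_*=u$ if $d\ge3$.

Let $t_0=r_0^2\ell^{-4}=s^{-1}\ell^{-144}$. For $|x|\ge r_0$, \eqref{eq:tail} and \eqref{eq:llt} give
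\[
G(x)\le Ct_0e^{-\ell^2/2}+C\int_{t_0}^{5\tau}t^{-d/2}dt.
\]
This is at most $C\log\ell$ if $d=2$, and at most $\ell^Cs^{d/2-1}$ if $d\ge3$. In the latter case $\ell\le C\log K$, so (a) follows.

Similarly, for $i\ge1$ and a suitable $\beta$, \eqref{eq:llt} gives
\[
\sup_x\E\psi(x-X_{i\tau})\le Cu_*\tau(i\tau)^{-d/2}\le\beta/(2i).
\]
By \eqref{eq:mto}, one factor of $\rho^{*j}$ is at most twice the law of $X_{(1+s)\tau}$. Each of the other factors is $|\rho|$ times a mixture in which the law of $X_\tau$ has weight $1/|\rho|$. So the left side of (b) is at most $\beta|\rho|^{j-1}\E[(1+Y)^{-1}]$, with $Y\sim\mathrm{Bin}(j-1,1/|\rho|)$. This expectation is at most $|\rho|/j$, proving (b).

For \eqref{eq:conflict}, we sum $\psi(x_v-x_{v'})$ over pairs of distinct particles in the same level. Suppose that their last common ancestor is in level $i$ and that they are in level $i+1+j$. That ancestor has two retained children with probability at most $2h$. Using (a) for $j=0$ and (b) for $j\geq 1$, the expected sum is at most
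\[
\sum_{i+j<n}|\rho|^i\,Ch\,\frac{\beta|\rho|^{2j}}{j\vee1}\le C\beta\,nh\,|\rho|^{2n}\log n.
\]
Finally $\log n\le C\log K$, and $|\rho|^{2n}\le Ce^{2nh}$ by \eqref{eq:laplace}, since $\alpha nh\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bbm}(i)]
We use natural units and put $n=\lceil T/h\rceil$. Levels $0,\dots,n$ contain at most $C\ell/h$ families on average. By Lemma~\ref{lem:family}, all of them are regular with probability $1-o(1)$. By \eqref{eq:conflict}, the probability that they are all regular and there is a conflict is at most $C(\log K)^CK^{-2\delta}=o(1)$. In view of Lemma~\ref{lem:couple}, it suffices to couple $\mathrm{BBM}$ to a free system whose families are conditioned to be regular.

That system is a binary tree of independent \emph{branches}. Each branch is a run of one-child families followed by a two-child family. The number of its families is geometric, and can be written $\lceil S/h'\rceil$, where $S$ is exponential with mean one and $h'=h(1+O(\alpha))$. The displacements $Y_1,Y_2,\dots$ of its one-child families may be taken i.i.d.\ and independent of $S$. They are isotropic, bounded by $b$, and have variance $h''=h(1+O(\alpha))$ per coordinate.

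As in \cite{EFPS}, we use a Skorohod embedding. Give each branch an independent Brownian motion $\mathsf B$. Let $T_0=0$, and let $T_i$ be the first time after $T_{i-1}$ at which $|\mathsf B-\mathsf B_{T_{i-1}}|$ reaches an independent copy of $|Y_1|$. We may then take $Y_i=\mathsf B_{T_i}-\mathsf B_{T_{i-1}}$. The differences $T_i-T_{i-1}$ are i.i.d., with mean $h''$ and variance at most $C\E|Y_1|^4\le Chb^2$. The lifetimes $S$ and the motions $\mathsf B$ define $\mathrm{BBM}$.

Let $D=\lceil2\log_2\ell\rceil$. The expected number of particles of $\mathrm{BBM}$ at time $T+1$ that have branched at least $D$ times is at most $2^{-D}e^{3(T+1)}=o(1)$. So we need only consider the first $D$ layers of the tree, which contain at most $2\ell^2$ branches. By Kolmogorov's inequality and Gaussian tail bounds, with probability $1-o(1)$ each of them satisfies
\[
\max_{i\le n}|T_i-ih''|\le\ell^{-1},\qquad
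\sup\big\{|\mathsf B_t-\mathsf B_{t'}|:t,t'\le T+2,\ |t-t'|\le\ell^{-3/4}\big\}\le\ell^{-1/3}.
\]

Fix a ray of the tree. Up to time $T+1$, its branching times in the two systems differ by at most $C(\alpha T+Dh)$. Also $|T_i-ih|\le\ell^{-1}+C\alpha T$. Both bounds are $o(\ell^{-3/4})$. In either system, the position at time $t\le T$ of a path along this ray is the sum of the displacements accumulated on at most $D$ branches. Corresponding terms differ by at most $\ell^{-1/3}+2b$. Hence $d_T\le D(\ell^{-1/3}+2b)\le\ell^{-1/4}$.
\end{proof}

\subsection{The first loop}

After time $\frac12\log\ell$ the dual contains paths that separate and later merge. Branching Brownian motion cannot imitate these.

\begin{lemma}\label{lem:birthday}
Let $d=2$, $u\ell\to\infty$ and $N^2/\ell\to\infty$. In natural units, start $N$ first-parent lineages in a disc of radius $2$. With probability tending to one, uniformly in their positions, two of them have coalesced by time $3$.
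\end{lemma}

\begin{proof}
Return to the original units. Until two of them are within distance $2R$, the lineages can be coupled to independent walks $X^1,\dots,X^N$. Let $I_{ij}$ be the amount of time in $[1/V,2/V]$ for which $|X^i-X^j|\le2R$. By \eqref{eq:llt} and the Markov property,
\[
\E I_{ij}\ge c,\qquad\E[I_{ij}\mid X^i]\le C,\qquad\E I_{ij}^2\le C\ell.
\]
Thus $\E[I_{ij}I_{ik}]\le C$ for distinct $i,j,k$, while disjoint pairs are independent. By Chebyshev's inequality, $\P[\sum I_{ij}=0]\le C(N^2\ell+N^3)/N^4\to0$. So, with probability tending to one, two lineages come within $2R$ by time $2/V$. By Lemma~\ref{lem:surv}, they then coalesce within time $\tau\le1/V$, except with probability $O(\N/\ell)=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bbm}(ii)]
Put $t_i=(\frac12+\frac{i\delta}3)\log\ell$, so that $t_3=T$. Let $\mathcal S$ be the event that, for $i=1$ or $i=2$, two paths of $\mathrm{BBM}$ that have split by time $t_i$ stay within $5\epsilon$ of each other throughout $[t_i+3,t_{i+1}]$. The expected number of pairs of paths is at most $2\ell^2$. Given the tree, each pair behaves in this way with probability at most $C\ell^{-c/\epsilon^2}$. Fix $\epsilon\in(0,1)$ so small that $\P[\mathcal S]\to0$.

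With probability tending to one, $\mathrm{BBM}$ has at least $\ell^{1/2+\delta/4}$ particles at time $t_1$ and is contained in $B_{2t_2}$ at time $t_2$. Choose one descendant at time $t_2$ of each of these particles. By the pigeonhole principle, $N=\lceil\ell^{1/2+\delta/5}\rceil$ of them lie in one unit disc.

If also $d_T\le\epsilon$ and $\mathcal S$ fails, then the dual has $N$ paths on $[0,t_2]$, at mutual uniform distance greater than $3\epsilon$, that end in one disc of radius $2$. This last event depends only on the dual up to time $t_2$. By the Markov property and Lemma~\ref{lem:birthday}, except with probability $o(1)$ two of these paths then have continuations that agree on $[t_2+3,t_3]$. The paths of $\mathrm{BBM}$ that approximate them have split by time $t_2$, and stay within $2\epsilon$ on that interval. So $\mathcal S$ occurs after all. Hence $\P[d_T\le\epsilon]\to0$.
\end{proof}

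\section{Proof of Theorem~\ref{thm:speed}}\label{sec:speed}

Following the descendants of the leading lineage shows that $\E M_t$ is superadditive, and \eqref{eq:mto} shows that $\E M_t\le Ct$. Hence
\begin{equation}\label{eq:fekete}
v_*:=\lim_{t\to\infty}\frac{\E M_t}{t}=\sup_{t>0}\frac{\E M_t}{t}<\infty.
\end{equation}
For fixed $t_0$, $M_t$ is at least a sum of $\lfloor t/t_0\rfloor$ independent copies of $M_{t_0}$, plus the displacement of one lineage over a time at most $t_0$. The law of large numbers gives $\E(M_t/t-v_*)^-\to0$, and $L^1$ convergence follows.

From now on $u\ge s^A$, and we use natural units, also for $v_*$. Put $L=(\log K)/\sqrt2$. Then $L\le C\ell$, and so $\alpha L^7\to0$. For a width $W\sim L$, set
\[
\theta=\pi/W,\qquad\gamma=\sqrt{2-\theta^2},\qquad J=\lceil1/h\rceil.
\]
The expansion \eqref{eq:speed} is immediate from the next two lemmas.

\begin{lemma}\label{lem:upper}
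There is a constant $A_1$ such that $v_*\le\gamma+CL^{-3}$ when $W=L+A_1\log L$.
\end{lemma}

\begin{lemma}\label{lem:lower}
There is a constant $A_2$ such that $v_*\ge\gamma-CL^{-3}$ when $W=L-A_2\log L$.
\end{lemma}

Both proofs use two consequences of \eqref{eq:laplace}. Taking $z=\sqrt2$ gives
\begin{equation}\label{eq:far}
\rho^{*k}\{x:x\cdot e>3kh\}\le e^{-kh}.
\end{equation}
Next, for $z=\gamma+i\phi$ we have $1+z^2/2-\gamma z=(\theta^2-\phi^2)/2$. So if $g(y)=e^{\gamma y}\sin(\phi y+\phi_0)$ with $|\phi|\le1$, then for $k\le J$,
\begin{equation}\label{eq:sine}
\int g(y+x\cdot e-\gamma kh)\,\rho^{*k}(dx)=e^{kh(\theta^2-\phi^2)/2}g(y)+O(\alpha kh\,e^{\gamma y}).
\end{equation}
The same holds for $\rho^-$. By the Markov property, the mean measure of $\Xi_{kh}$ is at most $\rho^{*k}$.

\subsection{The number of potential ancestors}

\begin{lemma}\label{lem:size}
If $t$ is a multiple of $h$, then $\E|\Xi_t|\le CK(1+t)^d$.
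\end{lemma}

\begin{proof}
We begin in the original units. Let $p_t=1-w_t$, with $p_0$ compactly supported. Only events that meet its support change $p$, and each adds at most one ball to the support. So $p$ is a non-explosive jump process. We claim that $\exp(-\lambda\int p_t)$ is a submartingale when $\lambda=C_0s/u$, for a large constant $C_0$.

Consider an event of radius $r$ on whose ball $p$ has mean $\bar p$. It changes $\int p$ by $\Delta=u|B_r|(I-\bar p)$, where $I$ is Bernoulli with mean $\bar p+s\bar p(1-\bar p)$. Thus
\[
\E\Delta=su|B_r|\,\bar p(1-\bar p),\qquad\E\Delta^2\ge\tfrac12u^2|B_r|^2\,\bar p(1-\bar p),\qquad|\lambda\Delta|\le1.
\]
Since $e^{-y}\ge1-y+y^2/3$ for $|y|\le1$, the drift of $\exp(-\lambda\int p)$ is at least
\begin{equation}\label{eq:drift}
\lambda s\,e^{-\lambda\int p}\int\Big(\frac{C_0}6|B_r|^2-|B_r|\Big)Q_r\,\mu(dr).
\end{equation}
Here $Q_r$ is the integral of $\bar p(1-\bar p)$ over the centre of the ball, that is,
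\[
Q_r=\int\frac{|B_r\cap B_r(z)|}{|B_r|^2}D(z)\,dz,\qquad D(z)=\int p(y)\big(1-p(y+z)\big)\,dy.
\]
Clearly $Q_r\le D^*:=\sup_{B_{2R}}D$. For numbers in $[0,1]$ we have $a_1(1-a_3)\le a_1(1-a_2)+a_2(1-a_3)$, and so $D(z)\le D(z')+D(z-z')$. Averaging over $z'\in B_{R/4}(z/2)$ gives $D^*\le C\int_{B_{5R/4}}D$. Therefore $Q_r\ge cD^*$ for $r\ge3R/4$. As $\mu([3R/4,R])>0$, \eqref{eq:drift} is non-negative for large $C_0$. This proves the claim.

Let $\Xi'$ be the dual started from a Poisson process of intensity $\lambda$ on a ball $B'$. Take $p_0=\epsilon\1_B$ for another ball $B$. Summing Proposition~\ref{prop:dual} against the Poisson weights gives
\[
\E(1-\epsilon)^{\Xi'_t(B)}=\E\exp\Big(-\lambda\int_{B'}p_t\Big)\ge\E\exp\Big(-\lambda\int p_t\Big)\ge e^{-\lambda\epsilon|B|}.
\]
Letting $\epsilon\downarrow0$ yields $\E\,\Xi'_t(B)\le\lambda|B|$.

In natural units the intensity is $\lambda(\sigma^2/V)^{d/2}\asymp K$. Take $B'$ to be the unit ball in these units. It contains a Poisson point with probability at least $\frac12$, and the descendants of such a point form a translate of $\Xi$. Hence $\E\,\Xi_t(B_a)\le CK(1+a)^d$ for every $a$. By \eqref{eq:far}, the expected number of lineages outside $[-3t,3t]^d$ is at most $2d$.
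\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
Let $t_k=kJh$, $n=\lceil L^5\rceil$ and $a=7\log L$. A \emph{chain} is a sequence of lineages $x_k\in\Xi_{t_k}$, each descended from the previous one. Its \emph{heights} are $y_k=x_k\cdot e-\gamma t_k$. An expected sum of non-negative terms over chains is bounded by integrating each increment against $\rho^{*J}$.

We first bound the quantity
\[
\Lambda_j=\E\sum_{\text{chains}}e^{y_j/L}\,\1\{y_1,\dots,y_{j-1}\in[0,W-2a],\ y_j>W-2a\},\qquad1\le j\le n.
\]
Let $g(y)=e^{\gamma y}\sin\theta y$ and $I=[a,W-a]$. On $I$ we have $g(y)\ge e^{\gamma y}/W$. From $y\in I$, a step $Y=x\cdot e-\gamma Jh$ can reach a point where $g<0$ only if $|Y|>a$. Taking $z=\gamma\pm1$ in \eqref{eq:laplace} gives $\int_{|Y|>a}e^{\gamma Y}d\rho^{*J}\le Ce^{-a}$. So by \eqref{eq:sine}, for $y\in I$,
\[
\int(g\1_I)(y+Y)\,d\rho^{*J}\le g(y)+C(\alpha+e^{-a})e^{\gamma y}\le(1+CL^{-6})g(y).
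\]
Iterate this $j-1$ times from $y=a$, and then take one unrestricted step. The expected sum of $e^{\gamma y_j}$ over the chains counted in $\Lambda_j$ is then seen to be at most $CW$. On these chains $e^{y_j/L}\le Ce^{\gamma(y_j-W+2a)}$. Since $\gamma W=\sqrt2\,W+o(1)$, we conclude that
\begin{equation}\label{eq:rise}
\Lambda_j\le CLe^{2\gamma a-\gamma W}\le CK^{-1}L^{21-\sqrt2A_1}.
\end{equation}

Now define
\[
\Phi(k)=\E\sum_{x\in\Xi_{t_k}}e^{(x\cdot e-\gamma t_k)/L},\qquad\Phi^*=\max_{k\le n}\Phi(k)<\infty.
\]
By Lemma~\ref{lem:size}, $\E|\Xi_{t_k}|\le N:=CKL^{5d}$ for $k\le n$. For each $x\in\Xi_{t_k}$ choose a chain that ends at $x$. If $y_j-y_i\le W-2a$ for all $i<j\le k$, then $y_k\le W$. Such lineages contribute at most $CN$ to $\Phi(k)$.

Otherwise, let $j$ be the first index with $y_j-\min_{i<j}y_i>W-2a$, and let $i$ attain this minimum. Then $y_i\le y_0=0$. Moreover the chain from $i$ to $j$, viewed from $x_i$, is one of those counted in $\Lambda_{j-i}$. We sum over $x_i\in\Xi_{t_i}$, over this part of the chain, and over the descendants of $x_j$ at time $t_k$. The Markov property gives
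\[
\Phi(k)\le CN+\sum_{i<j\le k}N\Lambda_{j-i}\Phi(k-j)\le CN+CL^{31+5d-\sqrt2A_1}\,\Phi^*,
\]
by \eqref{eq:rise}. With $A_1=31+5d$, we obtain $\Phi^*\le CN$, and so $\log\Phi(n)\le CL$.

The Markov property also shows that $\Phi$ is submultiplicative. By Jensen's inequality,
\[
\E M_{t_{kn}}-\gamma t_{kn}\le L\log\Phi(kn)\le CkL^2.
\]
Divide by $t_{kn}\ge kL^5$ and let $k\to\infty$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Let $n_0=\lceil100(\log L)/h\rceil$ and $n=\lceil L^4/h\rceil$. We apply Lemma~\ref{lem:couple} with the following retention rule. Every family is pruned. The particles in level $n_0$ are called \emph{roots}. A descendant $v$ of a root $o$, lying $k$ levels below it, has height and weight
\[
y_v=W-1+(x_v-x_o)\cdot e-\gamma kh,\qquad\omega_v=e^{\gamma(y_v-W+1)}.
\]
It is discarded if $y_v\notin[0,W]$. Retained particles have weight at most $e^{\sqrt2}$. From one level to the next, heights change by at most $2b\le1/L$.

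\medskip\noindent\emph{Step 1: the roots.}
Let $N_k$ be the size of level $k<n_0$. If none of its families is wild, then $N_{k+1}=N_k+Y$. Here $Y$ is the number of regular two-child families, which is binomial with success probability at least $h/2$. Since $(1+x)^{-1}\le1-x/2$ on $[0,1]$, induction gives
\[
\E[N_{n_0}^{-1};\text{ no wild family before level }n_0]\le(1-h/4)^{n_0}\le L^{-25}.
\]
Also $\E N_k\le CL^{100}$ for $k\le n_0$. We combine these bounds with Lemma~\ref{lem:family}, \eqref{eq:conflict} and \eqref{eq:far}. With probability $1-O(L^{-5})$, the number $N$ of roots lies in $[L^{20},L^{110}]$, every root has $x_o\cdot e\ge-3n_0h$, and there is no conflict in levels $0,\dots,n_0$. In Steps 2 and 3 we condition on the positions of the roots, with $N$ in this range.

\medskip\noindent\emph{Step 2: the weight in the strip.}
Let $\phi=\pi/(W+2/L)$ and $\tilde g(y)=e^{\gamma y}\sin(\phi(y+1/L))$. Then $\theta^2-\phi^2=O(L^{-4})$. The function $\tilde g$ is non-negative within one step of $[0,W]$, and $\tilde g(y)\ge L^{-2}e^{\gamma y}$ on $[0,W]$. By \eqref{eq:sine}, the expected sum of $\tilde g(y_v)$ over retained particles grows by a factor at most $1+ChL^{-4}$ per level. Hence, for any retained particle $v$ and any $k\le n$,
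\begin{equation}\label{eq:weight}
\text{its retained descendants $k$ levels later have expected total weight at most }\Gamma\omega_v,
\end{equation}
where $\Gamma=CL^2$. In particular their expected number is at most $\Gamma e^{\gamma W}$.

Let $Z_o$ be the total weight of the retained descendants of $o$ in level $n_0+n$. The function $g(y)=e^{\gamma y}\sin\theta y$ is non-positive at heights just outside $[0,W]$. So discarding particles there cannot decrease the sum of $g(y_v)$. By \eqref{eq:sine} and \eqref{eq:weight},
\[
\E Z_o\ge\sin\theta-C\alpha nh\,\Gamma\ge1/L.
\]
To bound the second moment, split pairs of descendants at their last common ancestor. It has two retained children with probability at most $2h$, and weights are bounded. So \eqref{eq:weight} gives $\E Z_o^2\le C\Gamma+Cnh\,\Gamma^3\le CL^{10}$. The $Z_o$ are independent, and therefore
\begin{equation}\label{eq:total}
\P\Big[\sum_oZ_o\le\frac N{2L}\Big]\le\frac{CL^{12}}N\le CL^{-8}.
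\end{equation}

\medskip\noindent\emph{Step 3: the weight lost to conflicts.}
Consider the particles counted in $\sum_oZ_o$ that have an ancestor, in a level after $n_0$, whose family is in conflict with the family of another retained particle. Let $Z'$ be their total weight. A retained particle $v$ has at most two retained children, each of weight at most $2\omega_v$. Thus by \eqref{eq:weight},
\begin{equation}\label{eq:lost}
\E Z'\le4\Gamma\sum_{k=1}^{n-1}\E\sum_{v\ne v'}\omega_v\,\psi(x_v-x_{v'}),
\end{equation}
where $v$ and $v'$ range over the retained particles of level $n_0+k$.

Fix a point $x$ and a retained particle. Sum $\psi(x-x_{v'})$ over the retained descendants $v'$ of that particle $j$ levels later, where $1\le j\le n$. For the first $(j-J)^+$ levels use the bound on their number, and for the others use Lemma~\ref{lem:conflict}(b). As $|\rho|^J\le C$, the expected sum is at most
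\[
\beta_j=C\Gamma e^{\gamma W}\beta/\min(j,J).
\]
Put $\beta_0=\beta$. Since $\log J\le CL$ and $n/J\le CL^4$, we have $\Sigma:=\sum_{j=0}^n\beta_j\le L^Ce^{\gamma W}/K$.

Pairs with different roots contribute at most $N^2\Gamma\Sigma$ to the double sum in \eqref{eq:lost}, by independence and \eqref{eq:weight}. Pairs with the same root are split at their last common ancestor, whose two children have independent descendants. Using Lemma~\ref{lem:conflict}(a) for the children themselves, these pairs contribute at most $CN\,nh\,\Gamma^2\Sigma$. Altogether,
\[
\E Z'\le L^{C_2}e^{\gamma W}/K\le L^{C_2-A_2}
\]
for small $s$, where $C_2$ does not depend on $A_2$. Take $A_2=C_2$. Then $\P[Z'\ge N/(2L)]\le2L^{-19}$.

\medskip\noindent\emph{Step 4: conclusion.}
By Step 1, \eqref{eq:total} and Step 3, with probability $1-O(L^{-5})$ some retained particle of level $n_0+n$ is living. By Lemma~\ref{lem:couple} it belongs to $\Xi_t$, where $t=(n_0+n)h\sim L^4$. Its height is non-negative, so on this event
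\[
M_t\ge\gamma nh-W-3n_0h\ge\gamma t-CL.
\]
On the complementary event, $M_t$ is at least the coordinate of the first-parent lineage, which has second moment $t$. By the Cauchy-Schwarz inequality,
\[
\E M_t\ge(1-CL^{-5})(\gamma t-CL)-C(tL^{-5})^{1/2}\ge\gamma t-CL.
\]
Now \eqref{eq:fekete} gives $v_*\ge\gamma-CL^{-3}$. This proves the lemma, and with it Theorem~\ref{thm:speed}.
\end{proof}

\end{document}
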